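\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremmain}{Theorem \ref{main}}
\newtheorem*{corollarymain}{Corollary \ref{idem}}
\newtheorem*{theoremcomm}{Theorem \ref{comm}}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}\def\CC{\mathbb{C}}
\def\cO{\mathcal{O}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cV{\mathcal{V}}
\def\hG{\widehat{G}}\def\LG{{}^LG}\def\hS{\widehat{S}}
\def\hg{\widehat{\mathfrak{g}}}\def\hs{\widehat{\mathfrak{s}}}\def\fl{\mathfrak{l}}
\def\one{\mathbf{1}}\def\B{\mathrm{B}}\def\Zl{\overline{\ZZ}_\ell}
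\def\Hom{\mathrm{Hom}}\def\End{\mathrm{End}}\def\Fr{\mathrm{Fr}}
\def\Bun{\mathrm{Bun}_G}\def\Gys{\mathrm{Gys}}\def\tr{\mathrm{tr}}
\def\id{\mathrm{id}}\def\pr{\mathrm{pr}}\def\ad{\mathrm{ad}}\def\Ad{\mathrm{Ad}}

\title{Congruences and formal degrees at non-banal primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a semisimple group over a non-archimedean local field of residual characteristic $p$, and let $\pi$ be an irreducible representation whose Fargues--Scholze parameter is irreducible and regular. We show that the formal degree of $\pi$ is given by the formula of Hiraga, Ichino and Ikeda, up to a power of $p$ and a rational factor whose numerator and denominator are bounded in terms of the root datum. There is no hypothesis on $p$ or on the ramification of $G$. As a consequence we compute the congruence number of $\pi$ in terms of its parameter at all non-banal primes $\ell\ne p$ above a bound independent of the field. This is a numerical form of local Langlands in families. The proof rests on a commutation relation between Chern classes and Hecke operators on $\mathrm{Bun}_G$, which turns infinitesimal deformations of parameters into self-extensions of representations.
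\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Local Langlands in families}
Let $F$ be a non-archimedean local field with residue field $\mathbb{F}_q$ of characteristic $p$. For a quasi-split group over $F$, Dat, Helm, Kurinczuk and Moss \cite{DHKM} conjecture that the ring of functions on the stack of Langlands parameters over $\ZZ[\sqrt q^{-1}]$ is the endomorphism ring of a Gelfand--Graev representation. Informally, representations should be exactly as congruent as their parameters. This is known for $\mathrm{GL}_n$ \cite{HM}, and \cite{DHKM} proves it for symplectic, unitary and odd special orthogonal groups after inverting an integer divisible by all non-banal primes. Those are the primes at which a supercuspidal representation can be congruent to something other than its unramified twists.

Fargues and Scholze \cite{FS} attach a semisimple parameter to every irreducible representation of every reductive group, in such a way that congruent representations have congruent parameters. The difficulty lies in the converse. We show, for an arbitrary semisimple group and a large class of supercuspidal representations, that the congruences predicted by the parameter do occur, and that there are no others, up to a bounded error.

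\subsection{Congruence numbers and formal degrees}
Let $G$ be the group of $F$-points of a connected semisimple $F$-group. Fix a Haar measure for which open pro-$p$ subgroups have volume in $p^\ZZ$. The formal degree $d(\pi)$ of a supercuspidal representation $\pi$ is then a rational number. The central idempotent $e_\pi$ is $d(\pi)$ times the character of $\pi^\vee$, so the denominator of $d(\pi)$ governs the congruences of $\pi$.

Let $I\subset W$ be the inertia and Weil groups of $F$. A semisimple parameter $\phi:W\to\LG(\CC)$ is \emph{irreducible} if its centralizer in $\hG$ is finite. In that case the connected centralizer $\hS$ of $\phi(I)$ is a torus, and Frobenius acts on it by an automorphism $w$ of finite order. One can twist $\phi$ on tame inertia by any $t\in\hS$ with $w(t)=t^q$. The number of such twists is
\[J_\phi=\det\bigl(q-w\mid \hg_\CC^{\,\phi(I)}\bigr)=q^{\dim\hS}L(1,\Ad\circ\phi)^{-1},\]
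and those of $\ell$-power order are congruent to $\phi$ modulo $\ell$. Local Langlands in families therefore suggests that $d(\pi)^{-1}$ and $J_\phi$ agree away from $p$, up to a small factor.

The conjecture of Hiraga, Ichino and Ikeda \cite{HII} makes the same prediction. It says that $d(\pi)$, suitably normalized, is $|\gamma(0,\Ad\circ\phi,\psi)|$ times a rational number attached to the centralizer of $\phi$, and
\begin{equation}\label{gamma}
|\gamma(0,\Ad\circ\phi,\psi)|\in p^{\frac12\ZZ}\cdot\det(1-w)\,J_\phi^{-1}.
\end{equation}

\subsection{Regular parameters}
\begin{definition}\label{regular}
A parameter $\phi$ is \emph{regular} if, for every non-zero $Y\in\hg_\CC^{\,\phi(I)}$, there are $\sigma\in I$ and an algebraic representation $V$ of $\LG$ with $\tr(Y\phi(\sigma)\mid V)\ne0$.
\end{definition}

Here $\LG$ is the minimal finite form of the $L$-group. The condition says that characters detect the infinitesimal tame twists of $\phi|_I$. It places no restriction on wild inertia. It holds whenever $\hg_\CC^{\,\phi(I)}=0$, for all irreducible tame parameters of split adjoint groups, and for all irreducible parameters of inner forms of $\mathrm{PGL}_n$. In general it holds for all but a proportion $O(1/q)$ of the tame twists of any irreducible parameter (Remark \ref{examples}).

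\subsection{The main theorem}
\begin{theoremmain}
There is an integer $N\ge1$, depending only on the absolute root datum of $G$, with the following property. Let $\pi$ be an irreducible smooth complex representation of $G$ whose Fargues--Scholze parameter $\phi$ is irreducible and regular. Then
\[d(\pi)=\frac{a}{b}\cdot\frac{p^k}{J_\phi}\]
for some $k\in\ZZ$ and some positive divisors $a,b$ of $N$.
\end{theoremmain}

By \eqref{gamma}, the formal degree conjecture holds for $\pi$ up to a power of $\sqrt p$ and a factor from a finite set. That set does not depend on $F$ or on $\pi$. The theorem applies, for instance, to $\mathrm{E}_8$ over any local field of residual characteristic $2$. It uses no construction of supercuspidal representations.

\subsection{An application to congruences}
\begin{corollarymain}
Let $\phi$ be irreducible and regular, and let $\ell\nmid pN$ be prime. Let $e$ be a sum of idempotents $e_\pi$ of distinct representations with parameter $\phi$. Let $P$ be a finitely generated projective smooth $\Zl[G]$-module with $e(P[1/\ell])\ne0$. Then, for $c\in\ZZ$,
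\[c\,e(P)\subseteq P\quad\Longleftrightarrow\quad v_\ell(c)\ge v_\ell(J_\phi).\]
\end{corollarymain}

In particular, the $\ell$-part of $J_\phi$ is the exact denominator of the idempotent of the $L$-packet in the Bernstein centre. If $\pi$ is generic, it is also the exact denominator of $e_\pi$ in the endomorphism ring of the corresponding Gelfand--Graev representation. The reduction of $\phi$ modulo $\ell$ is allowed to be reducible.

\subsection{A commutation relation}
A modification of $G$-bundles on the Fargues--Fontaine curve has a characteristic class in degree $2$. It gives a morphism $\xi:\one\to S_\fl(1)[2]$ from the unit Hecke kernel to the kernel of a lattice $\fl$ in the adjoint representation. This morphism commutes with Hecke operators at other points of the curve, and we compute the error along the diagonal.

\begin{theoremcomm}
For every representation $U$ of $\LG$, the commutator of $\xi$ at a leg $x$ with $S_U$ at a leg $y$ is the Gysin image, from the diagonal $x=y$, of the map $U\to\fl\otimes U$ given by a non-degenerate Casimir tensor.
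\end{theoremcomm}

\subsection{Proof of the main theorem}
We fix $\ell\neq p$ and prove two inequalities between $v_\ell(d(\pi)^{-1})$ and $v_\ell(J_\phi)$.

In Section \ref{lowersec} we integrate $\xi$ around loops in the Weil group. This gives natural self-extensions of every sheaf modulo $\ell^n$, and by the commutation relation they deform the action of inertia on Hecke operators in a known way. They split on projective representations. The product of $\dim\hS$ of these vanishing statements is a determinant, and it forces $J_\phi$ to divide $d(\pi)^{-1}$.

In Section \ref{uppersec} we show that the components of $\xi$ give $\dim\hS$ classes of degree $2$ on a lattice in $\pi$, killed by the elementary divisors of $q-w$. They control the Chern classes of every finite $\ell$-subgroup of $G$, and this gives the opposite divisibility.

Both arguments lose a bounded number of factors $1-\zeta$, where $\zeta$ is a root of unity. The total error in valuation is thus $O(1/\ell)$. Since $d(\pi)J_\phi$ is rational, the error vanishes for large $\ell$. This is why no hypothesis on the reduction of $\phi$ is needed.

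\subsection{What is not proved}
We prove neither the conjecture of \cite{DHKM} nor that of \cite{HII} in full. The method gives no information about the exponent $k$, which should be governed by the Artin conductor of $\Ad\circ\phi$, and it does not identify $a/b$. Regularity is used in both inequalities. Parameters with non-trivial monodromy are not treated.

\subsection{Connections}
The formal degree conjecture has been established for explicit or endoscopic parametrizations in many cases. See \cite{HII,ILM,BP} for classical groups, \cite{FOS} for unipotent representations, \cite{Schwein,Ohara} for regular and non-singular supercuspidal representations, and \cite{Takanashi} for $\mathrm{G}_2$. For tame groups with $p$ prime to the order of the Weyl group, Cotner and Feng \cite{CF} compare Kaletha's parameters with those of Fargues and Scholze. In these ranges the existing results are more precise than ours; the point of Theorem \ref{main} is that it covers all groups and all $p$. For recent progress on families at non-banal primes for classical groups, see Girsch and Kurinczuk \cite{GK}.

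The class $\xi$ comes from the derived Satake category \cite{BF,YZ}; see \cite{Bando} for mixed characteristic. Dat \cite{Dat} used a Chern class operator of this kind on the Lubin--Tate and Drinfeld towers. Beraldo \cite{Beraldo} explained that, for a complex curve, derived Satake should make differential operators on the stack of local systems act on the automorphic category. Theorem \ref{comm} is a first-order version of this principle, with torsion coefficients, for the Fargues--Fontaine curve. Related commutator relations for curves over finite fields are due to Liu and Wang \cite{LW} and Wang \cite{Wang}.

The self-extensions of Section \ref{lowersec} imitate Goldman's Hamiltonian flows \cite{Goldman}. Bounding an adjoint Selmer group by a congruence number through geometric classes goes back to Flach \cite{Flach}; compare Wiles' numerical criterion \cite{Wiles}. The Koszul argument of Section \ref{uppersec} is adapted from Carlson \cite{Carlson}, and the trace identities are those of \cite{Procesi}.

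\section{Notation}

Let $\mathbf G$ be a connected semisimple $F$-group and $G=\mathbf G(F)$. Write $\LG=\hG\rtimes\Gamma$ over $\ZZ$, where $\Gamma$ is the image of $W$ in the pinned automorphisms of $\hG$, and $\hg=\mathrm{Lie}\,\hG$. Representations of $\LG$ are algebraic and on finite projective modules. The action of $\hg$ on $U$ is denoted by $\rho_U$. We fix the following data, which depend only on $\LG$.
\begin{enumerate}
\item An $\LG$-stable lattice $\fl\subseteq\hg$ which, as a $\hG$-module, is a direct sum of dual Weyl modules.
\item A finite set $\cV$ of representations over $\overline\ZZ$ whose characters generate the algebra of class functions on $\LG_{\overline\QQ}$. By the Leibniz rule, it suffices to take $V\in\cV$ in Definition \ref{regular}.
\item The invariant tensor $\mathsf K\in\hg_\QQ\otimes\hg_\QQ$ whose Cartan component is the form $\mathsf K(\lambda,\mu)=\sum_\alpha\langle\alpha,\lambda\rangle\langle\alpha,\mu\rangle$ on weights of $\hG$. Here $\alpha$ runs over the absolute roots of $\mathbf G$.
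\end{enumerate}

Let $\ell\ne p$ be prime. Let $K/\QQ_\ell$ be a sufficiently large finite extension containing $\sqrt q$, with ring of integers $\cO$ and valuation $v$ such that $v(\ell)=1$. We write $\Lambda$ for a quotient $\cO/\ell^n$. Fix an arithmetic Frobenius $\Fr\in W$, a surjection $t_\ell:I\to\ZZ_\ell$ with kernel $I^\ell$, and $s\in I$ with $t_\ell(s)=1$.

A quantity is \emph{bounded} if it is bounded in terms of $\LG$ alone. A non-zero $\delta\in\cO$ is \emph{small} if $(\ell-1)v(\delta)$ is bounded. Bounded non-zero integers are small. So are differences of distinct roots of unity, and products of a bounded number of small elements. The letter $\delta$ denotes a small element which may change from line to line. We write $a\preceq b$ if $a$ divides $\delta b$.

\section{Chern classes and Hecke operators}

\subsection{Recollections}
We work with small v-stacks over $\overline{\mathbb F}_q$ and write $D(Y)=D_{\text{\'et}}(Y,\Lambda)$, a $\Lambda$-linear stable $\infty$-category. Equalities of morphisms are understood in the homotopy category. Put $X=\mathrm{Div}^1$, and write $\B H$ for the classifying stack of a group $H$. We use the following results of \cite{FS}.

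\begin{enumerate}
\item The map $X\to\ast$ is proper and cohomologically smooth of dimension one (II.1.21). For every $Y$, pullback $D(Y\times\B W^k)\to D(Y\times X^k)$ is fully faithful (IV.7.2).
\item A representation $U$ of $(\LG)^k$ defines a kernel $S_U$ on the Hecke stack with $k$ legs. It is universally locally acyclic and relatively perverse over $\Bun\times X^k$. The functor $U\mapsto S_U$ takes tensor products to convolution and is compatible with restriction to diagonals (VI.9, VI.11, IX.2). In particular, with legs $x$ and $y$,
\begin{equation}\label{swap}
S_U^x*S^y_{U'}\simeq S_{U\boxtimes U'}\simeq S^y_{U'}*S^x_U .
\end{equation}
Away from the diagonal this is the tautological isomorphism, up to sign. On the diagonal it is the commutativity constraint.
\item The Hecke stack is fibred in affine Grassmannians over $\Bun\times X^k$. Hence there are no morphisms $S_U\to S_{U'}$ of negative degree, and those of degree zero are the locally constant functions $\Bun\to\Hom(U,U')$. Dual Weyl modules correspond to the costandard sheaves ${}^pj_*$ (VI.7; cf.\ \cite[\S13]{MV}).
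\item The kernels define Hecke operators $T_U:D(\Bun)\to D(\Bun\times\B W^k)$, whose underlying endofunctors preserve compact objects (IX.2).
\end{enumerate}
We order convolution so that $S*S'$ acts by $T_S\circ T_{S'}$. Kernels also act on $D(\Bun\times Y)$ for an auxiliary stack $Y$. We regard smooth $\Lambda[G]$-modules as sheaves on $\Bun$ through extension by zero from the open stratum $\B G$, which is fully faithful on derived categories.

\subsection{Gysin maps}
The untilts define a sheaf of rings $\cO^\sharp$ on $X$, and the roots of unity in $\cO^\sharp$ define the Tate twist $\Lambda(1)$. A vector bundle on the Fargues--Fontaine curve over $Y$ restricts, on the variable divisor, to an $\cO^\sharp$-bundle on $Y\times X$. It therefore has Chern classes in $H^{2i}(Y\times X,\Lambda(i))$.

Let $x:Y\to X$ have graph $i_x$. The tautological section of $\cO(x)$ trivializes it away from the graph, so its first Chern class refines to a map
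\begin{equation}\label{purity}
\Lambda\to i_x^!\Lambda(1)[2].
\end{equation}
This is the purity isomorphism. Indeed, the target is a local system of rank one by smoothness. The map is non-zero modulo the maximal ideal at each geometric point, since a local equation of $x$ has no $\ell$-th root on a punctured neighbourhood. It identifies the dualizing complex of $X$ with $\Lambda(1)[2]$.

On $X^2$, with coordinates $(x,y)$, we pull back Tate twists from the first factor. Let $Y$ be a stack over $X^2$, and let $i$ be the inclusion of the preimage of the diagonal $\Delta$. For $\cA,\cB\in D(Y)$ and $f:i^*\cA\to i^*\cB$, define
\[\Gys(f):\cA\to i_*i^*\cA\xrightarrow{f}i_*i^*\cB\to i_*i^!\cB(1)[2]\to\cB(1)[2],\]
where the third arrow is the product with \eqref{purity}. This construction is natural in $\cA$ and $\cB$. It commutes with pullback over $X^2$, tensor products and proper pushforward. If $\cB$ is a kernel $S_U$, the third arrow is an isomorphism by universal local acyclicity. In that case every morphism $\cA\to\cB(1)[2]$ which vanishes away from $\Delta$ has the form $\Gys(f)$.

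\begin{lemma}\label{diagonal}
The class $[\Delta]=\Gys(1)\in H^2(X^2,\Lambda(1))$ has zero annihilator in $\Lambda$, and its restriction to $\Delta$ is zero.
\end{lemma}
\begin{proof}
Its integral over the first factor is $1$. By Poincar\'e duality, integration identifies $H^2(X,\Lambda(1))$ with $\Lambda$. By the Lefschetz formula, the integral of $[\Delta]|_\Delta$ is the Euler characteristic of $R\Gamma(X,\Lambda)=R\Gamma(W,\Lambda)$. This is zero, as the complex is the fibre of $\Fr-1$ on the perfect complex $R\Gamma(I,\Lambda)$.
\end{proof}

\subsection{The class of a modification}
For a $\mathbf G$-bundle $\cE$ over $Y$, put $\mathrm{ch}(\cE)=(c_1^2-2c_2)(\ad\,\cE)\in H^4(Y\times X,\Lambda(2))$. This is the pullback of a universal class. A modification $\cE\dashrightarrow\cE'$ at $x$ identifies the two classifying maps away from the graph of $x$. It therefore lifts $\mathrm{ch}(\cE')-\mathrm{ch}(\cE)$ canonically to cohomology with supports in the graph. By \eqref{purity} we obtain
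\[h(\cE,\cE')\in H^2(Y,x^*\Lambda(1)).\]
The class $h$ is additive under composition of modifications at $x$. By excision, it depends only on the restriction of the modification to a neighbourhood of the graph. Suppose that, on an \'etale neighbourhood, $\ad\,\cE=\bigoplus_i\cF_i$ and $\ad\,\cE'=\bigoplus_i\cF_i(ix)$. The formula for the Chern classes of a twist by a line bundle gives
\begin{equation}\label{torus}
h(\cE,\cE')=2\sum_i i\,c_1(\cF_i|_x).
\end{equation}
The remaining term is a multiple of $c_1(\cO(x)|_x)$, which vanishes by Lemma \ref{diagonal}.

Cup product with $h$ defines $h_U:S_U\to S_U(1)[2]$. It is natural in $U$, and by additivity
\begin{equation}\label{leibniz}
h_\one=0,\qquad h_{U\otimes U'}=h_U*1+1*h_{U'}.
\end{equation}

\begin{lemma}\label{offdiag}
Under \eqref{swap}, the morphisms $h_U*1$ and $1*h_U$ agree away from the diagonal. They also agree after restriction to the diagonal.
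\end{lemma}
\begin{proof}
If $x\ne y$, a modification at $y$ changes nothing near the graph of $x$. This proves the first assertion. The difference is thus $\Gys(f)$ for some $f$. Its restriction to the diagonal is $f\cdot[\Delta]|_\Delta=0$.
\end{proof}

Let $\tilde h_U=(h_U*1)\circ\mathrm{coev}:\one\to S_{\End(U)}(1)[2]$. Choose an $\LG$-equivariant retraction $\End(\fl_\QQ)\to\fl_\QQ$ of $\rho_\fl$. Choose an integer $N_0\ge1$ such that $N_0$ times this retraction is integral and $N_0\mathsf K\in\fl\otimes\fl$. Applying $N_0$ times the retraction to $\tilde h_\fl$ gives
\[\xi:\one\to S_\fl(1)[2].\]

\begin{lemma}\label{factor}
For each representation $U$ of $\LG$ over $\ZZ$ there is an integer $N_U\ge1$, depending only on $\LG$ and $U$, such that $N_U(N_0\tilde h_U-\rho_U\circ\xi)=0$.
\end{lemma}
\begin{proof}
By naturality we may replace $U$ by $U\oplus\fl$. By \eqref{leibniz} and Lemma \ref{offdiag},
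\[\tilde h_{U_1\otimes U_2}=\tilde h_{U_1}\otimes1+1\otimes\tilde h_{U_2}.\]
Naturality for the coevaluation then shows that $\tilde h_{U^\vee}$ is minus the transpose of $\tilde h_U$. Hence, for every invariant tensor $t\in U^{\otimes a}\otimes U^{\vee\otimes b}$, the map $u\mapsto u\cdot t$ given by the action of the Lie algebra $\End(U)$ kills $\tilde h_U$.

Since $\LG_\QQ$ is reductive, finitely many of these maps have common kernel $\rho_U(\hg_\QQ)$. Let $R$ be the composite $\End(U_\QQ)\to\End(\fl_\QQ)\to\fl_\QQ$. Then $1-\rho_UR$ kills $\rho_U(\hg_\QQ)$. By complete reducibility it factors equivariantly through the sum of those maps. Now clear denominators.
\end{proof}

\subsection{The commutation relation}
For an invariant tensor $\Omega\in\fl\otimes\fl$, let $\Omega_U:U\to\fl\otimes U$ be the map obtained by letting the second factor act on $U$.

\begin{theorem}\label{comm}
Let $\Omega=\pm2N_0\mathsf K$, where the sign depends only on conventions. For every representation $U$ of $\LG$ over $\cO$,
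\[\xi*1-1*\xi=\Gys(\Omega_U):S_{\one\boxtimes U}\to S_{\fl\boxtimes U}(1)[2].\]
\end{theorem}
\begin{proof}
\emph{Existence and uniqueness of a residue.} The left side vanishes away from the diagonal, by Lemma \ref{offdiag} and the definition of $\xi$. So it equals $\Gys(\Omega'_U)$ for some $\Omega'_U:S_U\to S_{\fl\otimes U}$. The ambiguity in $\Omega'_U$ comes from morphisms $S_{\one\boxtimes U}\to S_{\fl\boxtimes U}(1)[1]$ defined away from the diagonal. Now $S_\fl$ is a sum of costandard sheaves for non-zero weights, so its $!$-restriction to the unit section lies in degrees $\ge2$. As $S_U$ has no endomorphisms of negative degree, there are no such morphisms.

Thus $\Omega'_U$ is unique. In particular it is natural in $U$ and compatible with change of $n$. In the limit we obtain, for each component $c$ of $\Bun$, an invariant element $\Omega'_U(c)\in\fl\otimes\End_\cO(U)$.

\emph{The residue is a tensor.} Suppose that $U_1,U_2$ have characters on $Z(\hG)^\Gamma$, so that they shift the components of $\Bun$ by some $c_1,c_2$. Move $\xi$ past $S_{U_1}*S_{U_2}$ one factor at a time. Uniqueness gives
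\[\Omega'_{U_1\otimes U_2}(c)=\Omega'_{U_1}(c)\otimes1+1\otimes\Omega'_{U_2}(c+c_1).\]
Exchanging $U_1$ and $U_2$ and subtracting, we get
\[\bigl(\Omega'_{U_1}(c)-\Omega'_{U_1}(c+c_2)\bigr)\otimes1=1\otimes\bigl(\Omega'_{U_2}(c)-\Omega'_{U_2}(c+c_1)\bigr).\]
Both sides are therefore of the form $y\otimes1\otimes1$ with $y\in\fl$ invariant, so they vanish. Hence $\Omega'_U$ is independent of $c$, and is a tensor derivation in $U$. By Tannaka duality it is induced by an $\LG$-invariant tensor $\Omega'\in\hg_K\otimes\hg_K$. On each $\Gamma$-orbit of simple factors, $\Omega'$ is a multiple of $\mathsf K$.

\emph{Computation of the multiple.} Fix such an orbit. Choose $b\in B(\mathbf G)$ whose Newton point is non-trivial and lies in the corresponding $F$-simple factor. A multiple $\lambda$ of the Newton cocharacter acts on $\cE=\cE_b$ and grades $\ad\,\cE=\bigoplus\cF_i$. Twisting through $\lambda$ gives a section
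\[(x,y)\mapsto\bigl(\cE\dashrightarrow\cE(\lambda x+\lambda y)\bigr)\]
of the Hecke stack over $X^2$. Let $\mu$ be the type of $\cE\dashrightarrow\cE(\lambda x)$. It is $\Gamma$-invariant, so the Weyl module $U$ of highest weight $\mu$ is a representation of $\LG$. By Lemma \ref{factor},
\[N_UN_0(h_U*1-1*h_U)=N_U\Gys\bigl((\rho_U\otimes\rho_U)\Omega'\bigr).\]

The section lies in the open Schubert cell in every fibre, and both convolution maps are isomorphisms there. So $S_{U\boxtimes U}$ pulls back to an invertible sheaf. On the right, $\Omega'$ acts on the highest weight line by its Cartan component $\Omega'(\mu,\mu)$. On the left, the two operators become the products with $h(\cE,\cE(\lambda x))$ and $h(\cE(\lambda y),\cE(\lambda x+\lambda y))$. By \eqref{torus}, these classes differ by
\[2\sum_i i^2\,\mathrm{rk}(\cF_i)\,c_1(\cO(y)|_x)=2\mathsf K(\mu,\mu)[\Delta].\]
Applying Lemma \ref{diagonal} for all $n$, we get $\Omega'(\mu,\mu)=\pm2N_0\mathsf K(\mu,\mu)\ne0$.
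\end{proof}

\subsection{Traces of powers of $h$}
Fix a geometric point of $X$ and trivialize $\ZZ_\ell(1)$ there. For $d\ge1$, let
\[z_d=\mathrm{ev}\circ(h_\fl^d*1)\circ\mathrm{coev}:\one\to\one[2d]\]
at this point. It is a class in $H^{2d}(\Bun,\Lambda)$.

Let $\mathbf T\subset\mathbf G$ be a maximal $F$-torus and $Q\subset\mathbf T(F)$ a finite $\ell$-group. For $\chi\in X^*(\mathbf T)$, let $\beta(\chi)\in H^2(Q,\Lambda)$ be the first Chern class of $\chi|_Q$. For a cocharacter $\mu$, put $\mu^*=2\sum_\alpha\langle\alpha,\mu\rangle\alpha$.

\begin{proposition}\label{chern}
The restriction of $z_d$ along $\B Q\to\B G\to\Bun$ is $\sum_\mu\beta(\mu^*)^d$, where $\mu$ runs over the absolute coroots of $\mathbf G$.
\end{proposition}
\begin{proof}
We consider only representations trivial on the centre of $\hG$, so that no signs occur. Let $R_U$ be the restriction of $T_U(\Lambda)$ to $\B Q\times X^k$. It is the cohomology of $S_U$ on the Beilinson--Drinfeld Grassmannian, and is a perfect complex with a smooth action of $Q\times W^k$. Away from the diagonal, the K\"unneth formula gives $R_{U\boxtimes U'}\simeq R_U\otimes R_{U'}$. Under it, $h_U*1$ acts as $h_U\otimes1$.

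The homotopy classes of $Q$-equivariant maps between the stalks of two such complexes form a local system on $X^k$. By purity, its sections extend uniquely across diagonals. So the K\"unneth isomorphism extends as such a section. Its symmetry, associativity and compatibility with $h$ persist, because they hold away from the diagonals. At our geometric point, $U\mapsto R_U\in D(\B Q)$ is therefore symmetric monoidal on homotopy categories, and $z_d|_Q=\tr(h^d\mid R_\fl)$.

The semi-infinite orbits for $\mathbf T$ give a $Q$-stable filtration of $R_\fl$, which the cup product with $h$ preserves. The graded piece indexed by $\mu$ is the weight space $\fl_\mu\otimes\Lambda$, placed in an even degree. A semi-infinite orbit is an increasing union of iterated affine space fibrations. So $h$ acts on this piece through its restriction to the $\mathbf T$-fixed point, which is $\beta(\mu^*)$ by \eqref{torus}, up to a uniform sign. The set of coroots is stable under $-1$, and the result follows from additivity of traces \cite{May}.
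\end{proof}

\section{Covariants and regular parameters}

In Sections 4--6, $\phi:W\to\LG(\cO)$ is a parameter which is irreducible and regular over $\overline K$, and $J=J_\phi$. Its image is finite, because a power of $\phi(\Fr)$ lies in the centralizer of $\phi$ in $\hG$.

\subsection{Covariants}
We write $T_U$ also for the endofunctor of $D(\Bun)$ at the geometric point. Each $\gamma\in W$ acts on it.

A \emph{covariant} $f:U\to U'$ is an expression built from morphisms of representations of $\LG$ and the operators $\gamma\in W$, using composition, tensor products and $\cO$-linear combinations. It defines a natural transformation $T_U\to T_{U'}$ for every $\Lambda$. It also has a \emph{value} $f(\phi)\in\Hom_\cO(U,U')$, obtained by substituting $\phi(\gamma)$ for $\gamma$.

The isomorphism \eqref{swap} is $W\times W$-equivariant on Hecke operators. Hence covariants commute with Hecke operators, and they obey the rules of a rigid symmetric monoidal category. In particular they have traces and partial traces. The covariants $\one\to\one$ are the excursion operators of \cite[VIII.4, IX.4]{FS}. By the definition of the Fargues--Scholze parameter, they act on a representation with parameter $\phi$ by their values.

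Say that $\cA\in D(\Bun)$ has \emph{type} $\phi$ if every excursion operator acts on it by its value. Then every $T_U\cA$ has type $\phi$. If $L$ is an $\cO$-lattice in a direct sum of representations with parameter $\phi$, then $L\otimes\Lambda$ has type $\phi$.

\begin{lemma}\label{CH}
Let $\cA$ have type $\phi$ and let $U$ have rank $d$. Let $f,\varepsilon,u$ be covariants $U\to U$.
\begin{enumerate}
\item If $f(\phi)=0$, then $d!\,f^d=0$ on $T_U\cA$.
\item Suppose that $u$ commutes with $\varepsilon$, that $\varepsilon(\phi)$ has rank one, and that $u(\phi)\varepsilon(\phi)=0$. Then $2^kk!\,u\varepsilon^{2k}=0$ on $T_U\cA$, where $k=d^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The antisymmetrizer vanishes on $U^{\otimes(d+1)}$. Compose it with $f^{\otimes d}\otimes1$ and take the trace over the first $d$ factors. The $(d+1)$-cycles contribute $\pm d!\,f^d$. Every other term has a factor $\tr(f^i)$ with $i\ge1$, which is an excursion operator of value zero.

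(2) Let $\varsigma$ be the flip of $U\otimes U$. The covariant $(1-\varsigma)(\varepsilon\otimes\varepsilon)$ has value zero. By (1), $2^kk!\,(1-\varsigma)(\varepsilon^k\otimes\varepsilon^k)=0$ on $T_{U\otimes U}\cA$. Compose with $u\otimes1$ and take the trace over the first factor. This gives $2^kk!\,(\tr(u\varepsilon^k)\varepsilon^k-u\varepsilon^{2k})=0$, and $\tr(u\varepsilon^k)$ has value zero.
\end{proof}

\subsection{Coordinates at a regular parameter}
Put $\hs=\hg_K^{\,\phi(I)}$ and $r=\dim\hs$, and let $\pr:\hg_K\to\hs$ be the $I$-equivariant projection. The traces in Definition \ref{regular} vanish on $[\hs,\hs]$. So the reductive Lie algebra $\hs$ is that of a torus $\hS$. We write $w$ for the action of $\phi(\Fr)$ on $\hs$, and for its transpose.

\begin{lemma}\label{coords}
\begin{enumerate}
\item There is $u_0\in\cO[I]$, with small augmentation $\delta_0$, which acts on $\hg_K$ as $\delta_0\pr$. Moreover $\delta_0$ kills $H^1(I,(\hg_\cO\cap\ker\pr)\otimes\Lambda)$.
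\item For $1\le j\le r$ there are $V_j\in\cV$, an element $\sigma_j\in I$ with $t_\ell(\sigma_j)$ small, and an eigenvalue $\zeta_j$ of $\phi(\sigma_j)$ on $V_j$, with the following property. If $\Pi_j$ is the projector onto the eigenspace, then the linear forms $\lambda_j(Y)=\tr(\Pi_jY\mid V_j)$ on $\hg_K$ restrict to a basis of $\hs^*$.
\item There are polynomials $f_j\in\cO[t]$ with $f_j(\phi(\sigma_j))=\delta\Pi_j$ on $V_j$.
\item Put $Y_i=\pr((\lambda_i\otimes1)\Omega)\in\hs$. The matrix $(\lambda_j(Y_i))$ lies in a finite subset of $\mathrm{GL}_r(\QQ)$ depending only on $\LG$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The group $\phi(I^\ell)$ has order prime to $\ell$. Lift its averaging idempotent to $u'\in\cO[I^\ell]$. Put $u_0=u'\prod_\zeta(s-\zeta)$, the product being over the eigenvalues $\zeta\ne1$ of $s$ on $\hg_K^{\,\phi(I^\ell)}$. Then $\delta_0=\prod(1-\zeta)$ is small. The cohomology group is a quotient of $(\hg_\cO\cap\ker\pr)^{I^\ell}/(s-1)$, which $\delta_0$ kills.

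(2) Let $V\in\cV$. By the Cayley--Hamilton theorem, the span of $\phi(I)$ in $\End(V_K)$ is generated by the $\phi(\sigma)$ with $\sigma\in I^\ell s^i$ and $1\le i\le\dim V$. It is therefore generated by the spectral projectors of these elements. Now apply regularity.

(3) Take the product of $t-\zeta$ over the other eigenvalues.

(4) By invariance, $\lambda_j(Y_i)=\Omega(\lambda_i\pr,\lambda_j\pr)$. The form $\lambda_j|_{\hs}$ is the differential of a character of $\hS$, namely a sum of at most $\dim V_j$ weights of $V_j$. Since $\Omega$ is definite on weights, the matrix is the Gram matrix of $r$ independent characters for a definite rational form.

It remains to see that $\hS$ lies in one of finitely many conjugacy classes. Its centralizer $\widehat M$ is a Levi subgroup, and $\hS$ is the identity component of $Z(\widehat M)^{\phi(I)}$. The group $\phi(I)$ acts on $Z(\widehat M)$ through a subgroup of the finite group $N_{\LG}(\widehat M)/\widehat M$, so there are finitely many possibilities.
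\end{proof}

\begin{remark}\label{examples}
We justify the examples in the introduction; they are not used below. Suppose that the centralizer in $\LG$ of some $g\in\phi(I)$ acts trivially on $\hs$. By Luna's slice theorem, the differentials of class functions at $g$ separate the points of $\hs$, so $\phi$ is regular. This covers irreducible tame parameters when $\LG=\hG$ is simply connected. If $\LG=\mathrm{SL}_n$, an irreducible parameter is multiplicity free on inertia, and the standard representation suffices.

Finally, let $\phi$ be any irreducible parameter. Its twist by $t\in\ker(q-w)\subset\hS$ is irreducible and regular as soon as distinct $\hS$-weight spaces of $\hg$ have no common inertial constituent after the twist. This excludes boundedly many values of $\mu(t)$, for each of finitely many non-zero characters $\mu$. Each such $\mu$ has order at least a constant times $q$ in $X^*(\hS)/(q-w)$. So the excluded proportion is $O(1/q)$.
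\end{remark}

\section{Existence of congruences}\label{lowersec}

\begin{proposition}\label{lower}
Let $P$ be a finitely generated projective smooth $\cO[G]$-module. Let $L$ be an admissible lattice in a finite direct sum of representations with parameter $\phi$. Let $\theta:P\to L$ and $\iota:L\to P$ satisfy $\theta\iota=a\in\cO$, with $\theta$ not divisible by a uniformizer. Then $J\preceq a$.
\end{proposition}

We may assume that $r\ge1$. Choose $m\ge1$ such that $\phi(\Fr^m)=1$ and $n:=v(q^m-1)\ge1$. We omit reduction of coefficients from the notation for $P$ and $L$.

Let $\cB$ be a sheaf with an action of $\ZZ^k$, and let $c$ be an endomorphism of the underlying sheaf. We write $[c]:\cB\to\cB[k]$ for the equivariant morphism obtained from $c$ by pushforward along $\ast\to\B\ZZ^k$. For $k=1$ this is the usual connecting map. The morphism $[c]$ becomes zero when the action is forgotten, and $f\circ[c]\circ g=[fcg]$ for equivariant $f,g$.

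\subsection{Self-extensions attached to loops}
In this subsection $\Lambda=\cO/\ell^n$. Fix $V\in\cV$ and $\tau\in I$, and put $\gamma=\tau\Fr^m$. Then $\gamma$ acts trivially on $\Lambda(1)$. Let $\alpha:\fl\to\one$ be the covariant $y\mapsto\tr(\gamma\circ\rho_V(y))$, and put
\[Y_\alpha=(\alpha(\phi)\otimes1)\Omega\in\hg_\cO.\]
The transformation $\alpha:T_\fl\to\id$ is naturally $\gamma^\ZZ$-equivariant, because $(\gamma,1)$ is central in the group $\gamma^\ZZ\times\gamma^\ZZ$ acting on $T_{V\boxtimes V^\vee}$. So, for $\cA\in D(\Bun\times Y)$, the composite $\alpha\xi$ is an element of
\[\Hom_{\Bun\times Y\times\B\gamma^\ZZ}(\cA,\cA[2])=\Hom(\cA,\cA[2])\oplus\Hom(\cA,\cA[1]).\]
Let $\partial_\cA:\cA\to\cA[1]$ be its second component. It is natural in $\cA$, and it commutes with pullback in $Y$ and with external products. We have $\partial_P=0$, since $P$ is projective. By Theorem \ref{comm},
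\begin{equation}\label{defect}
\partial_{T_U\cA}=T_U(\partial_\cA)+\vartheta_{U,\cA}\qquad\text{on }\Bun\times Y\times\B W,
\end{equation}
where $\vartheta_U$ is the corresponding component of $\alpha\circ\Gys(\Omega_U)$. Both $\alpha$ and $\Gys(\Omega_U)$ commute with Hecke operators at further legs, so $\vartheta_U$ does too.

\begin{lemma}\label{goldman}
There are elements $Z_1,\dots,Z_r\in\hg_\cO$ and $\epsilon\in\cO^\times$ with the following properties.
\begin{enumerate}
\item For every $U$, the restriction of $\vartheta_{U,P}$ along $\ZZ\to W$, $1\mapsto\sigma_j$, is $[c]$ for a covariant $c:U\to U$ with value $\rho_U(Z_j)$.
\item $\ell^{-n}\lambda_j(Z_j)\equiv\epsilon\,t_\ell(\sigma_j)\,\lambda_j\bigl((q-w)^{-1}\pr Y_\alpha\bigr)\pmod{\delta^{-1}\cO}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Descent to a finite cover.} Since $P$ is compact, $R\Hom(T_\fl P,P)=R\Hom(P,T_{\fl^\vee}P)$ is a complex of smooth $W$-modules. Its $\gamma^\ZZ$-cohomology is the colimit of its $W'$-cohomology over the groups $W'=I'\gamma^\ZZ$, where $I'\subset I$ is open and normal in $W$. So $\alpha_P$ is $W'$-equivariant for some such $W'$. We take $I'\subset\ker\phi$, so that $W'$ also fixes $Y_\alpha$. Let $X'\to X$ be the corresponding finite \'etale cover.

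The $W'$-equivariant endomorphism $\alpha\Omega_U$ of $T_UP$ corresponds to a $W$-equivariant map
\[\Lambda[W/W']\otimes T_UP\to T_UP,\]
under which $g\in W$ acts by the covariant $\alpha g^{-1}\Omega_U$. Here $g^{-1}$ acts on the factor $\fl$. The preimage of $\Delta$ in $X'\times X$ is the graph of $X'\to X$, and $\Lambda[W/W']$ has a tautological section there. By naturality of Gysin maps, $\alpha\circ\Gys(\Omega_U)$ is the action of the Gysin image of this section. That image is the class of the diagonal in
\[H^2(X'\times X,\Lambda[W/W'])=H^2(X'\times X',\Lambda).\]
Its slant product with the loop $\gamma$ in the first factor is a class
\[\nu\in H^1(W,\Lambda[W/W'])=H^1(X',\Lambda),\]
and $\vartheta_{U,P}$ is the action of $\nu$.

Choose a cocycle for $\nu$, and lifts $\sum_g n_g(\sigma)g\in\cO[W]$ of its values. Put $Z(\sigma)=\sum_g n_g(\sigma)\Ad\phi(g)Y_\alpha$ and $Z_j=Z(\sigma_j)$. Then (1) holds with $c=\sum_g n_g(\sigma_j)\alpha g^{-1}\Omega_U$.

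\emph{The class $\nu$ is ramified.} The defining property of the diagonal class gives $\int_{X'}\chi\cup\nu=\epsilon'\chi(\gamma)$ for all $\chi\in H^1(X',\Lambda)$, where $\epsilon'$ is a unit. Put $W_m=I\,\Fr^{m\ZZ}$, and let $\chi$ be the unramified class on $W_m$ with $\chi(\gamma)=1$. By the projection formula, $\chi\cup\mathrm{cor}_{W'}^{W_m}\nu$ has unit integral. The cup product of two unramified classes vanishes. So $\mathrm{cor}\,\nu$ is ramified modulo the maximal ideal of $\Lambda$.

Corestriction is induced by $\Lambda[W/W']\to\Lambda[W/W_m]$. On $I$, the image of $\nu$ is a $W$-equivariant homomorphism $I\to\Lambda[W/W_m]$. It is therefore a unit multiple of
\[\sigma\mapsto t_\ell(\sigma)\sum_{i=0}^{m-1}q^{-i}\Fr^i.\]
As $w^m=1$, we have $\sum_{i<m}q^{-i}w^i=q^{1-m}(q^m-1)(q-w)^{-1}$. Thus, for a unit $\epsilon$,
\[\pr Z(\sigma)\equiv\epsilon\,\ell^n\,t_\ell(\sigma)(q-w)^{-1}\pr Y_\alpha\pmod{\delta_0^{-1}\ell^n\hg_\cO}.\]

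\emph{Removing the projection.} Modulo $\ell^n$, the map $Z$ is a cocycle. By Lemma \ref{coords}(1), $\delta_0^2(1-\pr)Z$ is a coboundary on $I$ modulo $\ell^n$. The form $\lambda_j$ kills the image of $\sigma_j-1$, and it maps $\hg_\cO$ into $\delta^{-1}\cO$ by Lemma \ref{coords}(3). So $\lambda_j(Z_j)\equiv\lambda_j(\pr Z_j)$ modulo $\delta^{-1}\ell^n\cO$. This proves (2).
\end{proof}

\subsection{A determinant}
Now let $\Lambda=\cO/\ell^{rn}$. Let $k_j$ be the rank of $\Pi_j$, and put $U_j=V_j^{\otimes k_j}$ and $\omega_j=\zeta_j^{k_j}$. Let $E_j$ be the product of $\Pi_j^{\otimes k_j}$ with the antisymmetrizing idempotent. It is a projector of rank one, and
\begin{equation}\label{compress}
\tr(E_j\rho_{U_j}(Y))=\lambda_j(Y)\qquad(Y\in\hg_K).
\end{equation}
Apply Lemma \ref{CH}(2) with $u=\sigma_j-\omega_j$, and with $\varepsilon$ the composite of $f_j(\sigma_j)^{\otimes k_j}$ and the antisymmetrizer. We obtain covariants $\varepsilon_j:U_j\to U_j$ which commute with $\sigma_j$ and satisfy
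\begin{equation}\label{eigen}
\varepsilon_j(\phi)=\delta E_j,\qquad(\sigma_j-\omega_j)\varepsilon_j=0\ \text{ on }T_{U_j}\cA\text{ for all $\cA$ of type $\phi$.}
\end{equation}

Let $T=T_{U_1}\cdots T_{U_r}$, regarded as a functor to $D(\Bun\times\B\ZZ^r)$ with the $j$-th generator acting by $\sigma_j$ on the $j$-th leg. Let $T_0$ be the underlying endofunctor. Put
\[M=R\Hom(T_0P,TP)\in D(\Lambda[\ZZ^r]).\]
Since $T_0P$ is compact, the formation of $M$ commutes with derived reduction modulo $\ell^n$.

A tuple $c=(c_1,\dots,c_r)$ of covariants $c_j:U_j\to U_j$ defines $\sum_j[c_j]:T\to T[1]$, and hence a map $M\to M[1]$. Call $c$ \emph{null} if this map vanishes modulo $\ell^n$. The null tuples form an $\cO$-module, which contains the tuples of scalars divisible by $\ell^n$.

\begin{lemma}\label{null}
For each pair $(V,\tau)$ there is a null tuple with $c_j(\phi)=\rho_{U_j}(Z_j)$.
\end{lemma}
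\begin{proof}
Work modulo $\ell^n$. Apply \eqref{defect} $r$ times, and use $\partial_P=0$ and Lemma \ref{goldman}(1). This gives $\partial_{TP}=\sum_j[c_j]$ for a tuple with the stated values. Forgetting the action, we get $\partial_{T_0P}=0$. By naturality for the evaluation map $\mathrm{ev}:T_0P\boxtimes M\to TP$,
\[\partial_{TP}\circ\mathrm{ev}=\mathrm{ev}\circ(\partial_{T_0P}\boxtimes1)=0.\]
By adjunction, $\partial_{TP}$ induces the zero map $M\to M[1]$.
\end{proof}

\begin{lemma}\label{det}
If $c_1,\dots,c_r$ are null tuples, with $c_i=(c_{ij})_j$, then
\[\delta\,a\,\det\bigl(\ell^{-n}\tr(E_jc_{ij}(\phi))\bigr)\in\cO.\]
\end{lemma}
\begin{proof}
Each of the $r$ maps $M\to M[1]$ factors through $M\otimes^L_\Lambda\ell^n\Lambda[1]$. The multiplication map from the $r$-th derived tensor power of $\ell^n\Lambda$ to $\Lambda$ is determined by its effect on $H^0$, so it is zero. Hence the composite $M\to M[r]$ is zero.

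On the other hand, $[c_{ij}][c_{i'j}]=0$, because this product depends on $[c_{ij}]$ only after the action on the $j$-th leg is forgotten. Classes on different legs anticommute. So the composite is induced by $\pm[C]$, where
\[C=\sum_{\varsigma\in\mathfrak S_r}\mathrm{sgn}(\varsigma)\,c_{\varsigma(1)1}\otimes\dots\otimes c_{\varsigma(r)r}.\]

Let $\omega$ be the rank one $\Lambda[\ZZ^r]$-module given by $(\omega_j)_j$, and let $\varepsilon=\varepsilon_1\otimes\dots\otimes\varepsilon_r$. A morphism between objects with $\ZZ$-action lifts to an equivariant one as soon as it commutes with the generator up to homotopy. Apply this one leg at a time, using \eqref{eigen}. We obtain equivariant maps
\[T_0L\boxtimes\omega\to TL,\qquad TL\to T_0L\boxtimes\omega,\]
both with underlying map $\varepsilon$.

The first, preceded by $T_0\theta$ and followed by $T\iota$, gives a map $\omega\to M$. The module $\Hom_G(P,L)$ is finite free over $\cO$, so it has a linear form $\eta$ with $\eta(\theta)=1$. Composing $T\theta$, the second map, the partial trace over $U_1\otimes\dots\otimes U_r$, and $\eta$, we get
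\[M\to R\Hom(T_0P,T_0L)\otimes\omega\to R\Hom(P,L)\otimes\omega\to\omega.\]
The composite $\omega\to M\xrightarrow{[C]}M[r]\to\omega[r]$ lies in $H^r(\ZZ^r,\Lambda)=\Lambda$. Covariants are natural, $\theta\iota=a$, and $L$ has type $\phi$. So this composite equals, up to sign,
\[a\,\tr(\varepsilon C\varepsilon)(\phi)=\delta\,a\,\det\bigl(\tr(E_jc_{ij}(\phi))\bigr).\]
It vanishes in $\cO/\ell^{rn}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $\mathfrak M\subset K^r$ be the $\cO$-module of vectors $(\ell^{-n}\tr(E_jc_j(\phi)))_j$, for $c$ null. It contains $\cO^r$. By Lemma \ref{null}, \eqref{compress} and Lemma \ref{goldman}(2), it also contains
\[\delta\cdot\bigl(t_\ell(\sigma_j)\,\lambda_j((q-w)^{-1}\pr Y_\alpha)\bigr)_j\]
for every pair $(V,\tau)$.

Since $\phi(\Fr^m)=1$, we have $\alpha(\phi)(y)=\tr(\phi(\tau)y\mid V)$. Take $V=V_i$, let $\tau$ run over the powers of $\sigma_i$, and form the linear combination given by $f_i$. This replaces $\pr Y_\alpha$ by a small multiple of $Y_i$. The determinant of the resulting $r$ vectors is $\delta\det(\lambda_j(Y_i))/J$. Lemma \ref{det} and Lemma \ref{coords}(4) now give $J\preceq a$.
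\end{proof}

\section{An upper bound for congruences}\label{uppersec}

Let $L$ be an admissible lattice in an irreducible representation $\pi$ with parameter $\phi$. In this section $\Lambda=\cO/\ell^n$ is arbitrary, and no constant depends on $n$. We again write $L$ for $L\otimes\Lambda$.

At the geometric point, $\xi$ is a natural transformation $\id\to T_\fl[2]$. Because it is defined over $X$, it satisfies
\[\sigma\xi=\xi\quad(\sigma\in I),\qquad\Fr\,\xi=q'\xi,\]
where $q'=q^{\pm1}$ according to conventions. As $w$ has finite order and rational characteristic polynomial, $\det(q'-w)$ is a unit multiple of $J$ in either case.

\subsection{The components of $\xi$}
\begin{lemma}\label{components}
There are covariants $x_i:\fl\to\one$ and $y_i':\one\to\fl$, and elements $b_i\in\cO$, for $1\le i\le r$, with the following properties. We have $\prod b_i\preceq J$. If $\kappa_i=x_i\xi:\id\to\id[2]$, then
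\[\delta\xi=\sum_i y_i'\kappa_i\qquad\text{and}\qquad b_i\kappa_i=0\qquad\text{on }L.\]
\end{lemma}
\begin{proof}
Let $\mathfrak X\subset\hs^*$ be the set of restrictions to $\hs$ of the values of covariants $\fl\to\one$. It is a $w$-stable $\cO$-module whose elements are integral on $\fl_\cO\cap\hs$. It contains $\delta\lambda_j$ for each $j$, so it is a lattice. Choose covariants $x_i$ which give a basis of $\mathfrak X$ such that $(q'-w)\mathfrak X=\bigoplus a_i\cO x_i$. Then $\prod a_i$ is a unit multiple of $J$.

Contract $\Omega$ with the covariant $\tr(f_i(\sigma_i)\rho_{V_i}(-))$ and apply $u_0$. This gives a covariant $\one\to\fl$ with value $\delta Y_i$. By Lemma \ref{coords}(4), the integral matrix pairing these values with the $x_k$ has small determinant. So there are covariants $y_k:\one\to\fl$ with values in $\hs$, and a small $\delta_1$, such that $(x_iy_k)(\phi)$ is $\delta_1$ times the identity matrix.

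The covariant $\Psi=(\delta_1-\sum_iy_ix_i)\,u_0:\fl\to\fl$ has value zero, and
\[\Psi\xi=\delta_0\delta_1\xi-\delta_0\sum_iy_i\kappa_i.\]
Let $d$ be the rank of $\fl$. By Lemma \ref{CH}(1), $d!\,\Psi^d\xi=0$ on $L$. Expanding, we find $\delta_2\xi=\sum_iy_i'\kappa_i$ on $L$, where
\[\delta_2=d!\,(\delta_0\delta_1)^d,\qquad y_i'=d!\,\delta_0\sum_{k=0}^{d-1}(\delta_0\delta_1)^k\Psi^{d-1-k}y_i.\]
The values of the $y_i'$ lie in $\hs$.

Let $x:\fl\to\one$ be a covariant whose value vanishes on $\hs$. Then each $xy_i'$ is an excursion operator of value zero, so $\delta_2x\xi=0$ on $L$. By the choice of the $x_i$, we can write $a_ix_i=x'\circ(q'-\Fr)+x$ with $x$ of this kind. As $(q'-\Fr)\xi=0$, we may take $b_i=\delta_2a_i$.
\end{proof}

\subsection{Restriction to finite subgroups}
\begin{proposition}\label{upper}
Let $H\subset G$ be an open pro-$p$ subgroup, and let $Q\subset G$ be a finite $\ell$-group normalizing $H$. Then $|Q|\preceq J\dim\pi^H$.
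\end{proposition}
\begin{proof}
The group $Q$ normalizes a maximal torus over $\overline F$ \cite[II.5.16]{SpSt}. Its intersection $Q_0$ with that torus has bounded index, and is central in its own connected centralizer. So $Q_0$ lies in a maximal $F$-torus $\mathbf T$. We may therefore assume that $1\neq Q\subset\mathbf T(F)$. Take $\ell^n=|Q|$.

Let $\cB$ be the Koszul object of $L$ for $\kappa_1,\dots,\kappa_r$, as in Lemma \ref{koszul}. By that lemma and Lemma \ref{components}, multiplication by $b=\prod b_i$ on $L$ factors through $\cB$.

By Lemma \ref{factor}, $N_\fl N_0z_d$ is the composite of $\xi$ with a natural transformation $T_\fl\to\id[2d-2]$. By Lemma \ref{components}, a small multiple of $z_d$ is therefore the sum of a combination of the $\kappa_i$ and a transformation which vanishes on $L$. Natural transformations of the identity of even degree commute with each other. So Lemma \ref{koszul}(2) gives $(\delta z_d)^k=0$ on $\cB$, with $k$ bounded.

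Restrict $\cB$ to $\B G$ and take $H$-invariants. We get $\cB^H\in D(\Lambda[Q])$. It is a finite iterated extension of shifts of $L^H$, so it is perfect over $\Lambda$. By Proposition \ref{chern}, $z_d$ acts on it as the $d$-th power sum of the classes $\beta(\mu^*)$. Let $R$ be the number of roots. By Newton's identities, each $R!\,\beta(\mu^*)^R$ lies in the ideal generated by $z_1,\dots,z_R$. The $\mu^*$ generate a subgroup of bounded index in $X^*(\mathbf T)$. So, if $\chi_1,\dots,\chi_t$ is a basis of $X^*(\mathbf T)$, then
\[\delta\beta(\chi_i)^{k'}=0\quad\text{on }\cB^H\]
for a bounded $k'$.

By Lemma \ref{koszul}(1), multiplication by $\delta^t$ on $\cB^H$ factors through $\cB^H\otimes C$, where
\[C=\bigotimes_i\mathrm{fib}\bigl(\beta(\chi_i)^{k'}:\Lambda\to\Lambda[2k']\bigr).\]
Regard the $\chi_i|_Q$ as complex characters. Up to shift, $C$ is the cochain complex of the product of the unit spheres in the representations $\chi_i^{\oplus k'}$. The group $Q$ acts freely on this product. So $C$, and hence $\cB^H\otimes C$, is perfect over $\Lambda[Q]$.

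Thus multiplication by $\delta^tb$ on $L^H$ factors through a perfect complex of $\Lambda[Q]$-modules. The $\Lambda$-linear trace of an endomorphism of such a complex lies in $|Q|\Lambda=0$. By cyclicity of the trace, $\delta^tb\dim\pi^H=0$ in $\cO/|Q|$. Since $b\preceq J$, the result follows.
\end{proof}

\section{Formal degrees}

Recall that open pro-$p$ subgroups have volume in $p^\ZZ$. By \cite[Theorem 1.1]{Scholze}, the Fargues--Scholze parameter of a complex representation does not depend on $\ell$ or on the isomorphism $\CC\simeq\overline\QQ_\ell$ used to define it. The parametrization is compatible with parabolic induction \cite[I.9.6]{FS}, so a representation with irreducible parameter is supercuspidal.

\begin{theorem}\label{main}
There is an integer $N\ge1$, depending only on the absolute root datum of $G$, with the following property. Let $\pi$ be an irreducible smooth complex representation of $G$ whose Fargues--Scholze parameter $\phi$ is irreducible and regular. Then $d(\pi)J_\phi=p^ka/b$ for some $k\in\ZZ$ and some positive divisors $a,b$ of $N$.
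\end{theorem}
\begin{proof}
Schneider and Stuhler \cite[II.3.1]{SS} give a finite resolution of $\pi$ by representations compactly induced from the spaces $\pi^{H_{\mathfrak f}}$, twisted by orientation characters. Here $\mathfrak f$ runs over the $G$-orbits of facets of the building, and $H_{\mathfrak f}$ is an open normal pro-$p$ subgroup of the compact stabilizer $G_{\mathfrak f}$. The representation $\pi$ is projective, of von Neumann dimension $d(\pi)$. Comparing dimensions gives
\begin{equation}\label{EP}
d(\pi)=\sum_{\mathfrak f}(-1)^{\dim\mathfrak f}\,\frac{\dim\pi^{H_{\mathfrak f}}}{\mathrm{vol}(G_{\mathfrak f})};
\end{equation}
cf.\ \cite[III.4]{SS}. In particular $d(\pi)\in\QQ$.

Fix $\ell\ne p$ and $\CC\simeq\overline\QQ_\ell$. For $K$ large, $\pi$ has a model over $K$ with an admissible lattice $L$ \cite[II.4]{Vig}. The finite image of $\phi$ can be conjugated into $\LG(\cO)$ \cite[\S6.8]{DHKM}.

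Apply Proposition \ref{upper} to $H_{\mathfrak f}$ and a Sylow $\ell$-subgroup of $G_{\mathfrak f}$. It shows that each term of \eqref{EP} lies in $(\delta J_\phi)^{-1}\cO$. Hence $\delta\,d(\pi)J_\phi\in\cO$.

For the opposite inequality, choose an open pro-$p$ subgroup $H$ and vectors $x\in L^H$ and $x^\vee\in(L^\vee)^H$ with $\langle x,x^\vee\rangle=1$. Put $P=C_c^\infty(G/H,\cO)$, and define
\[\theta(f)=\int_Gf(g)\,gx\,dg,\qquad\iota(y)(g)=\langle g^{-1}y,x^\vee\rangle.\]
The function $\iota(y)$ has compact support because $\pi$ is supercuspidal. The map $\theta$ is not divisible by a uniformizer, and $\theta\iota=d(\pi)^{-1}$ by Schur orthogonality. Proposition \ref{lower} gives $J_\phi\preceq d(\pi)^{-1}$.

We have shown that
\[|v_\ell(d(\pi)J_\phi)|\le\frac{C}{\ell-1}\qquad\text{for all }\ell\ne p,\]
where $C$ depends only on $\LG$. A given root datum admits only finitely many groups $\LG$, so we may take $C$ to depend only on the root datum. The left side is an integer. The theorem follows with $N=\prod_\ell\ell^{\lfloor C/(\ell-1)\rfloor}$, which is a finite product.
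\end{proof}

We take $C$ large enough to serve as the constant in Proposition \ref{lower} as well.

\begin{corollary}\label{idem}
Let $\phi$ be irreducible and regular, and let $\ell\nmid pN$ be prime. Let $e$ be a sum of idempotents $e_\pi$ of distinct representations with parameter $\phi$. Let $P$ be a finitely generated projective smooth $\Zl[G]$-module with $e(P[1/\ell])\ne0$. For $c\in\ZZ$, we have $c\,e(P)\subseteq P$ if and only if $v_\ell(c)\ge v_\ell(J_\phi)$.
\end{corollary}
\begin{proof}
Only finitely many of the $e_\pi$ are non-zero on $P[1/\ell]$, so we may descend everything to $\cO$. On $C_c^\infty(G/H,K)$, the operator $d(\pi)^{-1}e_\pi$ is convolution with a sum of matrix coefficients of a lattice. It therefore preserves $C_c^\infty(G/H,\cO)$, and hence $P$. By Theorem \ref{main}, $d(\pi)J_\phi$ is a unit. So $J_\phi e(P)\subseteq P$.

Conversely, suppose that $c\,e(P)\subseteq P$. The module $L=e(P)$ is a finitely generated lattice in a finite sum of integral supercuspidal representations, so it is admissible. Apply Proposition \ref{lower} to the surjection $\theta=e$ and to $\iota=c$. This gives $v_\ell(J_\phi)\le v_\ell(c)+C/(\ell-1)$. Both valuations are integers, and $C<\ell-1$ because $\ell\nmid N$.
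\end{proof}

Taking all the modules $P=C_c^\infty(G/H,\Zl)$ gives the statement about the Bernstein centre made in the introduction. For quasi-split $G$, each depth component of a Gelfand--Graev representation is finitely generated and projective \cite[\S5.2]{DHKM}. This gives the statement about its endomorphism ring.

\appendix

\section{Koszul objects}

Let $\mathcal D$ be a $\Lambda$-linear stable $\infty$-category. Let $\kappa_1,\dots,\kappa_r$ be $\Lambda$-linear natural transformations from the identity functor to even shifts of it, and let $\Phi_i$ be the fibre of $\kappa_i$. The \emph{Koszul object} of $\cA\in\mathcal D$ is $\cB=\Phi_1\cdots\Phi_r\cA$.

\begin{lemma}\label{koszul}
\begin{enumerate}
\item If $b_i\in\Lambda$ and $b_i\kappa_i=0$ on $\cA$, then $(\prod b_i)\,\id_\cA$ factors through $\cB$.
\item We have $\kappa_i^{2^r}=0$ on $\cB$. If $z$ is any such natural transformation which vanishes on $\cA$, then $z^{2^r}=0$ on $\cB$.
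\end{enumerate}
\end{lemma}
\begin{proof}
(1) Multiplication by $b_i$ on $\cA$ lifts to $s_i:\cA\to\Phi_i\cA$. Consider
\[\cA\xrightarrow{s_1}\Phi_1\cA\xrightarrow{\Phi_1s_2}\Phi_1\Phi_2\cA\to\dots\to\cB.\]
Its composite with the projection $\cB\to\cA$ is $\prod b_i$, because the $\Phi_i$ are $\Lambda$-linear.

(2) If $z^a$ and $z^b$ vanish on the outer terms of an exact triangle, then $z^{a+b}$ vanishes on the middle term. The object $\cB$ is an iterated extension of $2^r$ shifts of $\cA$, which proves the second assertion.

For any $\cA'$, the action of $\kappa_i$ on $\Phi_i\cA'$ becomes zero after projection to $\cA'$. So it factors through the boundary map of the defining triangle. That map is killed by $\kappa_i$, so $\kappa_i^2=0$ on $\Phi_i\cA'$. Finally, $\cB$ is an iterated extension of $2^{i-1}$ shifts of $\Phi_i\cdots\Phi_r\cA$.
\end{proof}

\end{document}
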